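\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\cG}{{\mathcal G}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Finitely generated simple groups of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

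\begin{abstract}
Every finite set of diffeomorphisms of a closed connected manifold, isotopic to the identity, lies in a finitely generated simple group of diffeomorphisms. The same holds within the groups of exact volume preserving, Hamiltonian and contact diffeomorphisms. In particular, finitely generated infinite simple groups can act smoothly and preserve a volume form, and they do so on every closed oriented manifold of dimension at least two.
\end{abstract}
\maketitle

\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

This paper constructs finitely generated infinite simple groups inside each of the classical groups of diffeomorphisms of a closed manifold. A recurring problem, surveyed in \cite{Fi}, is to decide how closely finitely generated groups of diffeomorphisms resemble linear groups, particularly when a volume form is preserved. By Malcev's theorem a finitely generated linear group is residually finite, so it is never infinite and simple. This leads to the following question.

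\medskip
\noindent{\it Which closed manifolds carry a nontrivial smooth action of a finitely generated infinite simple group? Can such an action preserve a volume form or a symplectic form?}
\medskip

Ghys and Sergiescu showed that Thompson's simple group $T$ acts smoothly on the circle (see \cite{GS}), and hence on any product with a circle. These actions have no invariant probability measure. Finitely generated simple groups which do preserve a probability measure were found by Matui among homeomorphisms of the Cantor set (see \cite{Mt}). Hyde--Lodha and Matte Bon--Triestino constructed finitely generated simple groups acting on the line (see \cite{HL}, \cite{MT}). To our knowledge there was no smooth construction valid on all closed manifolds, and no smooth volume preserving example on any closed manifold.

We show that neither the manifold nor the invariant form is an obstruction. Moreover the simple group can be chosen dense, and it can be required to contain finitely many prescribed elements. This refines the simplicity theorems of Thurston, Banyaga and Rybicki (see \cite{Th1}, \cite{Ba1}, \cite{Ba2}, \cite{Ry}): each of their groups is the directed union of its finitely generated simple subgroups. It is also an analogue of the theorem of Hall and Gorju\v{s}kin, that every countable group embeds in a finitely generated simple one (see \cite{Ha}, \cite{Go}, and \cite{DS} for left-orderable groups). Here, however, the larger group must extend the given action on the given manifold.

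The difficulty is that the natural construction does not terminate. One can write the given elements as products of commutators of elements with small support, and adjoin the latter to the group. But the new generators then need the same treatment. Furthermore, the usual proofs of simplicity use arbitrarily small supports, and a volume preserving group cannot shrink a support by conjugation. Two facts remove these difficulties.
\begin{enumerate}
\item A nontrivial normal subgroup of a dense subgroup of a simple group is again dense. It therefore displaces a ball which is fixed in advance, and supports of one size suffice.
\item Instead of an element $a$ with small support we adjoin a {\it balanced element}, made of $a$ and a disjoint copy of $a^{-1}$. Balanced elements and their conjugates produce the required commutators. Each of them is itself a commutator of one of its conjugates with a fixed element, so it calls for no further generators.
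\end{enumerate}

The simplicity of the ambient groups is used as a known result. We also use the double commutator argument of Higman and Epstein (see \cite{Hi}, \cite{Ep}). Other borrowed ideas are credited where they occur.

\section{Statement of the main theorems}

Throughout, $M$ is a closed connected smooth manifold of dimension $n\geq 1$. By a {\it classical group} we mean one of the following groups of $C^\infty$ diffeomorphisms of $M$.
\begin{itemize}
\item[(D)] The identity component $\Diff_0(M)$ of the diffeomorphism group.
\item[(V)] For a volume form $\mu$ and $n\geq 3$, the group of time-one maps of isotopies whose generating fields $X_s$ have $\iota_{X_s}\mu$ exact. This is the kernel of the flux homomorphism.
\item[(H)] The group $\Ham(M,\omega)$ of Hamiltonian diffeomorphisms of a symplectic form $\omega$. This includes area forms on surfaces.
\item[(K)] The identity component of the group of contactomorphisms of a cooriented contact structure $\xi$, where $n\geq 3$.
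\end{itemize}
Each classical group is simple as an abstract group. This is due to Thurston for (D) and (V) (see \cite{Th1}, \cite{Ba2}), to Banyaga for (H) (see \cite{Ba1}), and to Rybicki for (K) (see \cite{Ry}).

\begin{enumerate}
\item {\bf Simple subgroups of the classical groups}

\begin{theorem}\label{th: 1}
Let $\cG$ be a classical group. Every finite subset of $\cG$ is contained in a finitely generated infinite simple subgroup $G\subset\cG$ which is dense in $\cG$ for the $C^\infty$ topology.

The action of $G$ on $M$ is minimal. In the cases {\rm (V)} and {\rm (H)} it is ergodic for the invariant volume.
\end{theorem}

\begin{corollary}\label{co: many}
Every classical group contains $2^{\aleph_0}$ pairwise nonisomorphic dense finitely generated simple subgroups.
\end{corollary}

\item {\bf A general criterion}

A group $\cG\subset\Homeo(M)$ is {\it locally transitive} if, for every connected open set $U\subset M$, the elements of $\cG$ supported in $U$ act transitively on $U$.

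\begin{theorem}\label{th: 2}
Let $\cG\subset\Homeo(M)$ be simple and locally transitive. Assume that $\cG$ has a finitely generated subgroup which is dense for the uniform topology. Then every finite subset of $\cG$ is contained in a finitely generated simple subgroup of $\cG$.
\end{theorem}

\item {\bf Countable groups of diffeomorphisms}

\begin{theorem}\label{th: 3}
Let $r$ be a positive integer or $\infty$, with $r\neq n+1$. Every countable subgroup of $\Diff^r_0(M)$ is contained in a simple subgroup of $\Diff^r_0(M)$ generated by three elements.
\end{theorem}

\begin{corollary}\label{co: crit}
For every positive integer $r\neq 2$ there is an infinite simple group with three generators which acts faithfully on the circle by $C^r$ diffeomorphisms, and which has no nontrivial action on the circle of H\"older class $C^\beta$ for any $\beta>r$.
\end{corollary}
\end{enumerate}

\section{Preliminaries}

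In Sections \ref{se: supp}--\ref{se: bal} we fix a simple, locally transitive group $\cG\subset\Homeo(M)$. It is a topological group for the uniform topology, and density in these sections refers to that topology.

\subsection{Supports and commutators}\label{se: supp}

The {\it support} $\supp(g)$ of a homeomorphism $g$ is the closure of the set of points moved by $g$. For a subgroup $G\subset\cG$ and an open set $U$ put
$$G_U:=\{g\in G\mid \supp(g)\subset U\}.$$
We write $[g,h]:=ghg^{-1}h^{-1}$. Homeomorphisms with disjoint supports commute.

\begin{lemma}[Higman, Epstein (see \cite{Hi}, \cite{Ep})]\label{le: double}
Let $N$ be a normal subgroup of a group $G\subset\cG$, and let $V$ be open. If $\nu(V)\cap V=\emptyset$ for some $\nu\in N$, then $[g,h]\in N$ for all $g,h\in G_V$.
\end{lemma}
\noindent{\bf Proof.} The element $[g,\nu]=g\cdot\nu g^{-1}\nu^{-1}$ belongs to $N$. Its second factor is supported in $\nu(V)$, so it commutes with $g$ and $h$. Hence $[g,h]=[[g,\nu],h]\in N$. \qed

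\begin{lemma}\label{le: nonab}
For every nonempty open set $B$ the group $\cG_B$ is not abelian.
\end{lemma}
\noindent{\bf Proof.} By local transitivity there is $a\neq 1$ in $\cG_B$. Choose a nonempty open $U\subset B$ with $a(U)\cap U=\emptyset$, and $b\neq1$ in $\cG_U$. Then $aba^{-1}$ and $b$ have disjoint nonempty supports. \qed

\subsection{Dense subgroups}

\begin{definition}
An open set $V$ is {\it displaceable} if $g(\overline V)\cap\overline V=\emptyset$ for some $g\in\cG$.
\end{definition}

A sufficiently small neighborhood of any point is displaceable.

\begin{lemma}\label{le: normal}
Let $G\subset\cG$ be a dense subgroup, $N\neq\{1\}$ a normal subgroup of $G$, and $V$ a displaceable open set. Then $[g,h]\in N$ for all $g,h\in G_V$.
\end{lemma}
\noindent{\bf Proof.} The closure of $N$ in $\cG$ is a subgroup normalized by $G$. By continuity it is normalized by $\cG$. Since $\cG$ is simple, $N$ is dense.

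The condition $\nu(\overline V)\cap\overline V=\emptyset$ defines a nonempty open subset of $\cG$, because $\overline V$ is compact. Thus it holds for some $\nu\in N$, and Lemma \ref{le: double} applies. \qed

\begin{remark}
The set $V$ does not depend on $G$ or on $N$. For this reason we shall not need to contract it.
\end{remark}

\begin{definition}
Let $B$ be a nonempty open set. A subgroup $T\subset\cG$ is {\it sufficient for $B$} if every element of $\cG$ is a finite product of elements
$$g[a,b]g^{-1},\qquad g\in T,\quad a,b\in\cG_B.$$
\end{definition}

\begin{lemma}\label{le: suff}
A dense subgroup $T\subset\cG$ is sufficient for every nonempty open set $B$.
\end{lemma}
\noindent{\bf Proof.} By Lemma \ref{le: nonab} there are $a_0,b_0\in\cG_B$ with $[a_0,b_0]\neq1$. Since $\cG$ is simple, each of its elements is a product of conjugates of $[a_0,b_0]$ and of its inverse $[b_0,a_0]$.

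Put $C:=\supp(a_0)\cup\supp(b_0)$ and let $h\in\cG$. The set of $g\in\cG$ with $g^{-1}h(C)\subset B$ is an open neighborhood of $h$, so it contains some $g\in T$. The conjugates $a,b$ of $a_0,b_0$ by $g^{-1}h$ then belong to $\cG_B$, and
$$h[a_0,b_0]h^{-1}=g[a,b]g^{-1},\qquad h[b_0,a_0]h^{-1}=g[b,a]g^{-1}.$$
This proves the lemma. \qed

\subsection{Balanced elements}\label{se: bal}

\begin{lemma}\label{le: three}
Let $V$ be a nonempty open set. There are a coordinate ball $B\subset V$ and elements $\sigma,\tau\in\cG_V$ such that
\begin{enumerate}
\item the sets $B_1:=B$, $B_2:=\sigma(B_1)$ and $B_3:=\tau(B_2)$ are pairwise disjoint;
\item $\supp(\sigma)\cap B_3=\emptyset$ and $\supp(\tau)\cap B_1=\emptyset$.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} In a coordinate ball contained in $V$ take distinct points $m_1,m_2,m_3$ lying in this order on a segment. Let $U,U'\subset V$ be connected neighborhoods of the segments $[m_1,m_2]$ and $[m_2,m_3]$ such that $m_3\notin\overline U$ and $m_1\notin\overline{U'}$. Choose $\sigma\in\cG_U$ with $\sigma(m_1)=m_2$ and $\tau\in\cG_{U'}$ with $\tau(m_2)=m_3$. Any sufficiently small ball $B$ about $m_1$ has the required properties. \qed

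\medskip
For $a\in\cG_B$ write
$$a_1:=a,\qquad a_2:=\sigma a_1\sigma^{-1},\qquad a_3:=\tau a_2\tau^{-1}.$$
Then $a_i$ is supported in $B_i\subset V$.

\begin{definition}
The {\it balanced elements} associated with $a\in\cG_B$ are
$$\delta(a):=a_1a_2^{-1},\qquad \delta'(a):=a_1a_3^{-1}.$$
\end{definition}

The following identities are of the kind familiar from wreath products (compare \cite{Ha}).

\begin{lemma}\label{le: bal}
For all $a,b\in\cG_B$,
\begin{enumerate}
\item $\delta'(a)=\tau\delta(a)\tau^{-1}$;
\item $\delta(a)=[\delta'(a),\sigma]$;
\item $[a,b]=[\delta(a),\delta'(b)]$.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} (1) The element $\tau$ commutes with $a_1$ and conjugates $a_2$ to $a_3$.

(2) The element $\sigma$ commutes with $a_3$ and conjugates $a_1$ to $a_2$. Thus $\sigma\delta'(a)\sigma^{-1}=a_2a_3^{-1}$, and
$$[\delta'(a),\sigma]=a_1a_3^{-1}\cdot(a_2a_3^{-1})^{-1}=a_1a_2^{-1}.$$

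(3) The elements $a_2$ and $b_3$ commute with each other and with $a_1,b_1$. Hence $[a_1a_2^{-1},b_1b_3^{-1}]=[a_1,b_1]$. \qed

\subsection{Vector fields and their potentials}\label{se: pot}

In this section and the next, $\cG$ is a classical group. Let $\fg$ be the corresponding Lie algebra of vector fields, with the $C^\infty$ topology. It consists of the fields $X_\alpha$ associated with {\it potentials} $\alpha$ as follows.
\begin{itemize}
\item[(D)] $\alpha$ is a vector field, and $X_\alpha=\alpha$.
\item[(V)] $\alpha$ is an $(n-2)$-form, and $\iota_{X_\alpha}\mu=d\alpha$.
\item[(H)] $\alpha$ is a function, and $\iota_{X_\alpha}\omega=d\alpha$.
\item[(K)] $\alpha$ is a section of $TM/\xi$, and $X_\alpha$ is the unique contact field equal to $\alpha$ modulo $\xi$.
\end{itemize}
The flows of fields in $\fg$ lie in $\cG$, and $\cG$ preserves $\fg$.

In each case $\alpha\mapsto X_\alpha$ is a linear differential operator. By {\it cutting off} a locally defined field we mean multiplying a potential of it by a bump function. If $P$ is a local field preserving the structure, then
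\begin{equation}\label{eq: nat}
[P,X_\alpha]=X_{P\cdot\alpha},
\end{equation}
where $P\cdot\alpha$ denotes the Lie derivative.

Every point is the origin of a {\it standard chart}. In such a chart $\mu=dx_1\wedge\ldots\wedge dx_n$, or $\omega=\sum dp_i\wedge dq_i$, or $\xi$ is the kernel of
$$\lambda=dz+\tfrac12\sum_{i=1}^k(p_i\,dq_i-q_i\,dp_i),\qquad n=2k+1.$$
In the contact case we trivialize $TM/\xi$ by $\lambda$. In a standard chart, potentials are then functions with values in a fixed vector space $F$. In the four cases $F$ is $\R^n$, $\Lambda^{n-2}(\R^n)^*$, $\R$ and $\R$.

Let $Y_1,\ldots,Y_n$ be the coordinate fields in the first three cases, and the fields with potentials $1,p_i,q_i$ in the case (K). In that case they preserve $\lambda$. In all cases the $Y_j$ form a frame, have polynomial potentials, and preserve Lebesgue measure. Moreover $Y_j\cdot\alpha$ is the ordinary derivative of the $F$-valued function $\alpha$ along $Y_j$.

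\begin{lemma}\label{le: trans}
A classical group is locally transitive.
\end{lemma}
\noindent{\bf Proof.} Let $U$ be connected and open. Cutting off $Y_1,\ldots,Y_n$ near a point of $U$ gives fields in $\fg$ which are supported in $U$ and span the tangent space at that point. Therefore all orbits of $\cG_U$ in $U$ are open, and there is only one. \qed

\subsection{Polynomial fields}

Let $\fp$ be the Lie algebra of fields on $\R^n$ with polynomial potentials. The four algebras so obtained are the classical ones of Cartan. The next lemma is well known, and we include its proof for completeness.

\begin{lemma}\label{le: poly}
The Lie algebra $\fp$ is finitely generated.
\end{lemma}
\noindent{\bf Proof.} (D) Consider the subalgebra generated by the fields with coefficients of degree at most $3$. Since
$$[x_1^2\partial_1,x_1^d\partial_1]=(d-2)x_1^{d+1}\partial_1,$$
it contains every $x_1^d\partial_1$. This settles the case $n=1$. For $n\geq2$, its homogeneous components are stable under linear fields, hence under $GL_n^+(\R)$. So it contains $\ell^d\partial_v$ for all linear forms $\ell$ and vectors $v$ with $\ell(v)=1$. These fields span $\fp$.

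(V) The divergence free fields with homogeneous coefficients of degree $d$ form the kernel of the contraction
$$S^d(\R^n)^*\otimes\R^n\to S^{d-1}(\R^n)^*.$$
This kernel is an irreducible ${\mathfrak{sl}}_n$-module (see \cite[Lecture 15]{FH}). The bracket
$$[x_1^2\partial_2,\,x_1^{d-1}x_2\partial_3]=x_1^{d+1}\partial_3$$
is nonzero. By induction on $d$, the fields of degree at most $2$ generate $\fp$.

(H) The homogeneous polynomials of degree $d$ form an irreducible module over the symplectic Lie algebra of quadratic polynomials (see \cite[Lecture 17]{FH}). The Poisson bracket of $q_1^3$ and $p_1^d$ is nonzero of degree $d+1$. Thus the polynomials of degree at most $3$ generate all polynomials under the Poisson bracket.

(K) We claim that the potentials of total degree at most $3$ generate. On potentials independent of $z$ the bracket is, up to sign, the Poisson bracket. So all of these are obtained as in the case (H).

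Let $E$ be the Euler field in the variables $p_i,q_i$. The field with potential $h(z)$ is $P=h\partial_z+\frac12h'E$, and it satisfies $L_P\lambda=h'\lambda$. Consequently
\begin{equation}\label{eq: contact}
P\cdot\alpha=h\,\partial_z\alpha+\tfrac12h'E\alpha-h'\alpha.
\end{equation}
Take $h=z^2$, and let $\varphi(p,q)$ be homogeneous of degree $d$. Then
$$P\cdot(z^j\varphi)=(j+d-2)z^{j+1}\varphi.$$
The coefficient is nonzero for $j+d\geq3$, and the claim follows by induction on $j$. \qed

\begin{lemma}\label{le: span}
Let $D\subset\R^n$ be an open ball. Let $W$ be the linear span of the potentials $P\cdot\alpha$, where $P\in\fp$ and $\alpha\in C_c^\infty(D,F)$. Then $W=C_c^\infty(D,F)$ in the cases {\rm (D), (V), (K)}. In the case {\rm (H)}, $W$ contains all elements of $C_c^\infty(D,\R)$ with integral zero.
\end{lemma}
\noindent{\bf Proof.} A compactly supported function on $D$ with integral zero is the divergence of a compactly supported field $\sum f_jY_j$. That is, it equals $\sum Y_jf_j$. Applying this to each component shows that $W$ contains all compactly supported potentials with integral zero.

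It remains to check, except in the case (H), that the integrals $\int P\cdot\alpha$ span $F$.

In the case (D), the Euler field $P$ gives $\int P\cdot\alpha=-(n+1)\int\alpha$.

In the case (V), integration commutes with the action of ${\mathfrak{sl}}_n$. Since $n\geq3$, the module $F$ is irreducible and nontrivial, so ${\mathfrak{sl}}_n\cdot F=F$.

In the case (K), formula \eqref{eq: contact} with $h=z$ gives $\int P\cdot\alpha=-(k+2)\int\alpha$. \qed

\section{Construction of the groups}

We first construct a dense group, and then enlarge it to a simple one.

Generating dense groups by finitely many flows is a familiar method in complex geometry and in control theory (see \cite{An}, \cite{AS}). The use of ideals of fields with prescribed support goes back to \cite{SP}.

\begin{proposition}\label{pr: dense}
Every classical group $\cG$ has a finitely generated subgroup which is dense for the $C^\infty$ topology.
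\end{proposition}

\noindent{\bf Proof.}

{\bf Step 1. A finitely generated dense subalgebra of $\fg$.}

Let $P_1,\ldots,P_m$ generate $\fp$. Cover $M$ by finitely many balls $D$ in standard charts. For each $D$ choose a concentric ball $D'$ such that $\overline D\subset D'$ and $\overline{D'}$ is a closed ball in the same chart.

For each $D$ we cut off every $P_j$ in two ways. This gives fields $\widetilde P_j,Z_j\in\fg$ and a compact set $C\subset D'$ with
$$\widetilde P_j=P_j\ \text{ on } D',\qquad Z_j=P_j\ \text{ on } D,\qquad \supp(Z_j)\subset C.$$
Let $\fl$ be the closure in $\fg$ of the subalgebra generated by all these fields. We show that $\fl=\fg$.

\quad{\bf Step 1a. An ideal contained in $\fl$.}

Fix $D$, and put $\fm:=\{Z\in\fl\mid\supp(Z)\subset C\}$. Writing any $P\in\fp$ as a Lie polynomial in the $P_j$, we see that $P$ agrees on $D'$ with an element of $\fl$, and on $D$ with an element of $\fm$.

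Let $X\in\fg$ and $Z\in\fm$. A potential of $X$ is a limit of polynomials in the $C^\infty$ topology on $\overline{D'}$. Hence there are fields $X_i\in\fl$ converging to $X$ on $D'$. The brackets $[X_i,Z]$ belong to $\fm$. They converge to $[X,Z]$ on the whole of $M$, since all of these brackets vanish outside $C$. Thus $[\fg,\fm]\subset\fm$.

\quad{\bf Step 1b. Fields with potentials supported in $D$.}

Let $\alpha\in C_c^\infty(D,F)$ and $P\in\fp$. Choose $Z\in\fm$ equal to $P$ on $D$. By \eqref{eq: nat} and Step 1a,
$$X_{P\cdot\alpha}=[Z,X_\alpha]\in\fl.$$
By Lemma \ref{le: span}, $\fl$ contains $X_\beta$ for every $\beta\in C_c^\infty(D,F)$, subject to $\int\beta=0$ in the case (H).

In the cases (D), (V), (K), a partition of unity now gives $\fl=\fg$. In the case (H), every field in $\fg$ has a potential with integral zero for the symplectic volume. Since $M$ is connected, such a function is a sum of functions with integral zero, each supported in one ball of the cover. Again $\fl=\fg$.

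\medskip
{\bf Step 2. Passing to the group.}

Let $G_0$ be generated by $\exp(X)$ and $\exp(\sqrt2\,X)$, where $X$ runs over the finite set of fields chosen in Step 1. Let $H$ be the $C^\infty$ closure of $G_0$ in $\cG$, and put
$$\fh:=\{X\in\fg\mid\exp(sX)\in H\ \text{ for all } s\in\R\}.$$
The set $\fh$ is closed in $\fg$ and stable under multiplication by scalars. It contains the chosen fields, because $\Z+\sqrt2\,\Z$ is dense in $\R$.

It is stable under addition by the product formula
$$\exp(s(X+Y))=\lim_{i\to\infty}\big(\exp(sX/i)\exp(sY/i)\big)^i.$$
The classical formula gives uniform convergence on compact sets. Applied to the prolongations of $X$ and $Y$ to the jet bundles, it gives convergence of all derivatives.

For $X\in\fh$, the diffeomorphisms $\exp(sX)$ lie in $H$ and therefore preserve $\fh$. Differentiating at $s=0$ gives $[X,\fh]\subset\fh$. So $\fh$ is a closed subalgebra, and $\fh=\fg$ by Step 1.

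The flows of all fields in $\fg$ generate a nontrivial normal subgroup of the simple group $\cG$. Therefore $H=\cG$. \qed

\begin{proposition}\label{pr: simple}
Let $\cG\subset\Homeo(M)$ be simple and locally transitive. Let $V$ be a nonempty displaceable open set, and let $B,\sigma,\tau$ be as in Lemma \ref{le: three}. Let $G_0\subset\cG$ be a finitely generated, uniformly dense subgroup containing $\sigma$ and $\tau$. Let $T\subset G_0$ be a subgroup which is sufficient for $B$.

Then there is a group $G$ with $G_0\subset G\subset\cG$ such that
\begin{enumerate}
\item $G$ is finitely generated and simple;
\item $G$ is generated by $T$ and finitely many commutators of elements of $G_V$.
\end{enumerate}
\end{proposition}

\noindent{\bf Proof.}

{\bf Step 1. Choice of the generators.}

Take a finite generating set of $G_0$. Write each of its members as a product of elements $g[a,b]g^{-1}$ with $g\in T$ and $a,b\in\cG_B$. Let $A\subset\cG_B$ be the finite set of all $a$ and $b$ which occur. Define
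$$G:=\langle\, G_0,\ \delta(a)\mid a\in A\,\rangle.$$
This group is finitely generated and dense in $\cG$. The elements of $A$ themselves are not adjoined.

Since $\tau\in G_0$, Lemma \ref{le: bal}(1) shows that $\delta'(a)\in G$ for $a\in A$. Thus $\sigma$, $\tau$, $\delta(a)$ and $\delta'(a)$ all belong to $G_V$. By Lemma \ref{le: bal}(3), each chosen generator of $G_0$ is a product of elements
\begin{equation}\label{eq: gen}
g\,[\delta(a),\delta'(b)]\,g^{-1},\qquad g\in T,\quad a,b\in A.
\end{equation}

{\bf Step 2. Simplicity.}

Let $N\neq\{1\}$ be a normal subgroup of $G$. By Lemmas \ref{le: normal} and \ref{le: bal}(2),
$$\delta(a)=[\delta'(a),\sigma]\in N\qquad\text{for every } a\in A.$$
The elements $\delta'(b)$ and $g$ in \eqref{eq: gen} lie in $G$. Since $N$ is normal, it contains all the elements \eqref{eq: gen}, and hence it contains $G_0$. So $N$ contains all the generators of $G$, and $N=G$.

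\medskip
{\bf Step 3. Generation by $T$ and commutators.}

By \eqref{eq: gen}, $G$ is generated by $T$ and the elements $\delta(a),\delta'(a)$ with $a\in A$. Each $\delta(a)$ is a commutator in $G_V$. So is its conjugate $\delta'(a)$ by $\tau\in G_V$. \qed

\section{Proofs of the main theorems}

\subsection{The general criterion}

Let $\cG$ be as in Theorem \ref{th: 2}, and let $S\subset\cG$ be finite. Choose a nonempty displaceable open set $V$, and $B,\sigma,\tau$ as in Lemma \ref{le: three}. Let $G_0$ be generated by $S$, $\sigma$, $\tau$ and a finitely generated dense subgroup. By Lemma \ref{le: suff} we may take $T=G_0$ in Proposition \ref{pr: simple}. This proves Theorem \ref{th: 2}. \qed

\subsection{The classical groups}

A classical group $\cG$ satisfies the hypotheses of Theorem \ref{th: 2}, by Lemma \ref{le: trans} and Proposition \ref{pr: dense}. Apply that theorem to the given finite set together with the generators of a $C^\infty$ dense subgroup. We obtain a finitely generated simple group $G$ which is $C^\infty$ dense. Since $\cG$ is transitive, all orbits of $G$ are dense. In particular $G$ is infinite.

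In the cases (V) and (H), let $\varphi\in L^2(M)$ be $G$-invariant. The map $g\mapsto\varphi\circ g$ from $\cG$ to $L^2(M)$ is continuous, because $\cG$ acts by isometries and continuous functions are dense. Hence $\varphi$ is $\cG$-invariant. In a standard chart it is then locally invariant under small translations, so it is locally constant almost everywhere. As $M$ is connected, $\varphi$ is constant. This proves Theorem \ref{th: 1}. \qed

\subsection{The number of isomorphism classes}

Every classical group $\cG$ contains a flow $\rho_s$ for which there is a nonempty open set $U$ with
$$\rho_1={\rm id}\ \text{ on } U,\qquad \rho_s(U)\cap U=\emptyset\ \text{ for } \tfrac14\leq s\leq\tfrac34.$$
For $n=1$ take the rotations of the circle. For $n\geq2$ cut off the rotation of period one in the plane $(x_1,x_2)$ or $(p_1,q_1)$ of a standard chart. Then take for $U$ a small ball near the origin and away from the axis.

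Choose noncommuting $a,b\in\cG_U$. The commutator $[a,\rho_sb\rho_{-s}]$ depends only on $s$ modulo $1$. It is nontrivial for $s$ near $0$, and trivial for $\frac14\leq s\leq\frac34$. For $\theta\in\R$ put
$$R_\theta:=\{j\in\Z\mid[a,\rho_\theta^{\,j}\,b\,\rho_\theta^{-j}]=1\}.$$
Suppose that $1,\theta,\theta'$ are linearly independent over ${\bf Q}$. By Kronecker's theorem, for some $j$ the pair $(j\theta,j\theta')$ is close to $(0,\frac12)$ modulo $\Z^2$. Thus $R_\theta\neq R_{\theta'}$. Consequently there are $2^{\aleph_0}$ different sets $R_\theta$.

By Theorem \ref{th: 1}, each triple $(a,b,\rho_\theta)$ lies in a dense finitely generated simple subgroup. A countable group has only countably many triples of elements, so one isomorphism class accounts for only countably many sets $R_\theta$. This proves Corollary \ref{co: many}. \qed

\subsection{Countable subgroups and three generators}

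Let $\cG=\Diff_0^r(M)$, with $r$ as in Theorem \ref{th: 3}. We use three known facts.
\begin{enumerate}
\item[(a)] (Mather, Thurston, Epstein (see \cite{Ma}, \cite{Th1}, \cite{Ep})) The group $\cG$ is simple. The identity component of the group of compactly supported $C^r$ diffeomorphisms of $\R^n$ is perfect.
\item[(b)] (Fragmentation (see \cite[Chapter 2]{Ba2})) For every open cover of $M$, the group $\cG$ is generated by the time-one maps of isotopies compactly supported in members of the cover.
\item[(c)] (Le Roux--Mann (see \cite{LM})) Every countable subgroup of $\cG$ is contained in a finitely generated subgroup of $\cG$.
\end{enumerate}
The group $\cG$ is locally transitive. By smooth approximation $\Diff_0(M)$ is dense in $\cG$. So by Proposition \ref{pr: dense}, $\cG$ has a finitely generated dense subgroup.

Let $t$ be the time-one map of the gradient flow of a Morse function $\psi$. A sufficiently small neighborhood $V$ of a noncritical point satisfies
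$$\min_{t(\overline V)}\psi>\max_{\overline V}\psi.$$
Then $V$ is displaceable, and the sets $t^j(V)$, $j\in\Z$, are pairwise disjoint. Choose $B,\sigma,\tau$ for this $V$ as in Lemma \ref{le: three}.

Any finite subset of $M$ can be carried into $B$ by a diffeomorphism. Hence there is a second Morse function all of whose critical points lie in $B$. Let $f$ be the time-one map of its gradient flow. Every orbit of $f$ converges to a critical point, so the balls $f^j(B)$, $j\in\Z$, cover $M$. By (a) and (b), the cyclic group $T=\langle f\rangle$ is sufficient for $B$.

By (c), there is a finitely generated dense group $G_0$ containing $f,t,\sigma,\tau$ and the given countable group. Proposition \ref{pr: simple} gives a simple group $G\supset G_0$ and elements $c_1,\ldots,c_{2m}\in G_V$ such that
$$G=\langle\, f,\ [c_1,c_2],\ \ldots,\ [c_{2m-1},c_{2m}]\,\rangle.$$

We now store the $c_i$ in a single element, by the device of B.~H. Neumann and H.~Neumann (see \cite{NN}, and compare \cite{BEH} for simple groups acting on the Cantor set). Put
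$$u:=\prod_{j=1}^{2m}t^{2^j}c_j\,t^{-2^j}\in G,\qquad u_i:=t^{-2^i}u\,t^{2^i}.$$
The element $u_i$ is a product of elements supported in the disjoint sets $t^{2^j-2^i}(V)$. Its factor supported in $V$ is $c_i$.

For $i\neq i'$, the equality $2^j-2^i=2^{j'}-2^{i'}$ forces $j=i$ and $j'=i'$. Therefore $[u_i,u_{i'}]=[c_i,c_{i'}]$. It follows that $G=\langle f,t,u\rangle$, which proves Theorem \ref{th: 3}. \qed

\subsection{Critical regularity}

Kim and Koberda proved that for every integer $r\geq1$ there is a finitely generated group $Q\subset\Diff^r_0(S^1)$ which does not embed in $\Diff^\beta_0(S^1)$ for any real $\beta>r$ (see \cite{KK}). They also obtained countable simple groups with this property.

For $r\neq2$, Theorem \ref{th: 3} places $Q$ in a simple group $G\subset\Diff^r_0(S^1)$ with three generators. The group constructed there is dense, hence infinite. A nontrivial action of $G$ on the circle is faithful and preserves orientation. Its restriction to $Q$ shows that it cannot be of class $C^\beta$ with $\beta>r$. This proves Corollary \ref{co: crit}. \qed

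\begin{remarks}
\begin{enumerate}
\item Theorem \ref{th: 1} has no analogue for compactly supported diffeomorphisms of a connected open manifold. By Thurston's stability theorem, a nontrivial finitely generated group of such diffeomorphisms maps onto $\Z$ (see \cite{Th2}).
\item Finite generation cannot be replaced by finite presentation in Theorem \ref{th: 1}. There are only countably many finitely presented groups, so they cannot contain all the triples $(a,b,\rho_\theta)$. We do not know whether the groups (V) and (H) contain some finitely presented infinite simple group.
\item In the cases (V), (H) and (K) our proof gives no bound on the number of generators. We also do not know whether three can be lowered to two in Theorem \ref{th: 3}.
\end{enumerate}
\end{remarks}

\begin{thebibliography}{BEH}

\bibitem[AS]{AS} A. Agrachev and A. Sarychev, {\it Control on the manifolds of mappings with a view to the deep learning}, J. Dyn. Control Syst. {\bf 28} (2022).

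\bibitem[An]{An} R. B. Andrist, {\it Integrable generators of Lie algebras of vector fields on ${\bf C}^n$}, Forum Math. {\bf 31} (2019).

\bibitem[Ba1]{Ba1} A. Banyaga, {\it Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. {\bf 53} (1978).

\bibitem[Ba2]{Ba2} A. Banyaga, {\it The Structure of Classical Diffeomorphism Groups}, Kluwer, 1997.

\bibitem[BEH]{BEH} C. Bleak, L. Elliott and J. Hyde, {\it Sufficient conditions for a group of homeomorphisms of the Cantor set to be 2-generated}, J. Inst. Math. Jussieu {\bf 23} (2024).

\bibitem[DS]{DS} A. Darbinyan and M. Steenbock, {\it Embeddings into left-orderable simple groups}, J. London Math. Soc. {\bf 105} (2022).

\bibitem[Ep]{Ep} D. B. A. Epstein, {\it The simplicity of certain groups of homeomorphisms}, Compositio Math. {\bf 22} (1970), 165--173.

\bibitem[Fi]{Fi} D. Fisher, {\it Groups acting on manifolds: around the Zimmer program}, in: Geometry, Rigidity, and Group Actions, Univ. Chicago Press, 2011.

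\bibitem[FH]{FH} W. Fulton and J. Harris, {\it Representation Theory: A First Course}, Springer, 1991.

\bibitem[GS]{GS} \'E. Ghys and V. Sergiescu, {\it Sur un groupe remarquable de diff\'eomorphismes du cercle}, Comment. Math. Helv. {\bf 62} (1987).

\bibitem[Go]{Go} A. P. Gorju\v{s}kin, {\it Imbedding of countable groups in 2-generator simple groups}, Mat. Zametki {\bf 16} (1974).

\bibitem[Ha]{Ha} P. Hall, {\it On the embedding of a group in a join of given groups}, J. Austral. Math. Soc. {\bf 17} (1974).

\bibitem[Hi]{Hi} G. Higman, {\it On infinite simple permutation groups}, Publ. Math. Debrecen {\bf 3} (1954).

\bibitem[HL]{HL} J. Hyde and Y. Lodha, {\it Finitely generated infinite simple groups of homeomorphisms of the real line}, Invent. Math. {\bf 218} (2019).

\bibitem[KK]{KK} S.-h. Kim and T. Koberda, {\it Diffeomorphism groups of critical regularity}, Invent. Math. {\bf 221} (2020).

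\bibitem[LM]{LM} F. Le Roux and K. Mann, {\it Strong distortion in transformation groups}, Bull. London Math. Soc. {\bf 50} (2018).

\bibitem[Ma]{Ma} J. N. Mather, {\it Commutators of diffeomorphisms}, I, II, Comment. Math. Helv. {\bf 49} (1974) and {\bf 50} (1975).

\bibitem[MT]{MT} N. Matte Bon and M. Triestino, {\it Groups of piecewise linear homeomorphisms of flows}, Compos. Math. {\bf 156} (2020), arXiv:1811.12256.

\bibitem[Mat]{Mt} H. Matui, {\it Some remarks on topological full groups of Cantor minimal systems}, Internat. J. Math. {\bf 17} (2006).

\bibitem[NN]{NN} B. H. Neumann and H. Neumann, {\it Embedding theorems for groups}, J. London Math. Soc. {\bf 34} (1959).

\bibitem[Ry]{Ry} T. Rybicki, {\it Commutators of contactomorphisms}, Adv. Math. {\bf 225} (2010).

\bibitem[SP]{SP} M. E. Shanks and L. E. Pursell, {\it The Lie algebra of a smooth manifold}, Proc. Amer. Math. Soc. {\bf 5} (1954).

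\bibitem[Th1]{Th1} W. Thurston, {\it Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. {\bf 80} (1974).

\bibitem[Th2]{Th2} W. Thurston, {\it A generalization of the Reeb stability theorem}, Topology {\bf 13} (1974).

\end{thebibliography}

\end{document}
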